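\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\w}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\rstr}{\restriction}
\newcommand{\uU}{\mathcal U}
\newcommand{\hH}{\mathcal H}
\newcommand{\vV}{\mathcal V}
\newcommand{\fF}{\mathcal F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbf V}
\newcommand{\Pt}{\mathsf{Pt}}
\newcommand{\frakb}{\mathfrak b}
\newcommand{\frakc}{\mathfrak c}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}

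\begin{document}

\title[The Scarborough--Stone problem for sequential spaces]{Simple extensions and the Scarborough--Stone problem for sequential spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is consistent with ZFC that every product of first countable countably compact Hausdorff spaces is countably compact, and that the same holds for regular countably compact sequential spaces. Counterexamples are known under $\Diamond$ and under $\frakb=\frakc$, where they come from the method that also produces minimally generated Boolean algebras without convergent sequences. Hence the Scarborough--Stone problem for both classes is independent of ZFC. In our model a single ultrafilter provides limits for all sequences in all regular sequentially compact spaces of countable tightness.
\end{abstract}

\subjclass[2020]{Primary: 54D20, 54B10, 03E35. Secondary: 54D55, 06E15, 03E17.}
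\keywords{Scarborough--Stone problem, countable compactness, sequential spaces, minimally generated Boolean algebras, P-points, forcing}

\maketitle

\section{Introduction}

The \emph{Scarborough--Stone problem} \cite{SS66}, posed in 1966, asks whether every product of sequentially compact spaces is countably compact; see \cite{Vau07} for a survey. Nyikos and Vaughan \cite{NV92} found a Hausdorff counterexample in ZFC. Regular counterexamples have been obtained from additional axioms, for instance by Vaughan \cite{Vau76} under $\Diamond$ and by van Douwen \cite{vD84} under $\frakb=\frakc$. The factors in these two examples are even first countable. The strongest positive result we know of is due to Nyikos, Soukup and Veli\v{c}kovi\'c \cite{NSV95}: under PFA, products of hereditarily normal countably compact spaces are countably compact. Since PFA implies $\frakb=\frakc$, it gives a negative answer for first countable spaces.

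The first countable examples are built by a recursion which destroys convergent sequences one at a time, each time by splitting a single point. Dually, one builds a \emph{minimally generated} Boolean algebra in the sense of Koppelberg \cite{Kop89}; the translation is explained in \cite{Dow20}. The same method of \emph{simple extensions} gives the Efimov space of Dow and Shelah \cite{DS13} under $\frakb=\frakc$, and they pointed out its connection with the Scarborough--Stone problem. Sobota and Zdomskyy \cite{SZ21} used the method under $\Diamond$ to obtain a minimally generated algebra with the Nikodym property, and asked how far such hypotheses can be weakened. Behind that question lies a general one: do the objects produced by these recursions exist in ZFC?

We answer it negatively for the Scarborough--Stone examples, whatever method is used to construct them. The result is stated in terms of the following notion of Bernstein \cite{Ber70}.

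\begin{definition}
Let $\uU$ be a free ultrafilter on $\w$. A point $x$ is a \emph{$\uU$-limit} of a sequence $\langle x_n\colon n\in\w\rangle$ if $\{n\colon x_n\in O\}\in\uU$ for each neighbourhood $O$ of $x$. A space is \emph{$\uU$-compact} if every sequence in it has a $\uU$-limit.
\end{definition}

Limits along $\uU$ are computed coordinatewise, so a product of $\uU$-compact spaces is $\uU$-compact, and in particular countably compact.

\begin{theorem}\label{thm:main}
If ZFC is consistent, then it is consistent that $\frakc=\w_2$ and there is a free ultrafilter $\uU$ on $\w$ for which all of the following spaces are $\uU$-compact:
\begin{enumerate}[(1)]
\item regular sequentially compact spaces of countable tightness, and in particular regular countably compact sequential spaces;
\item first countable countably compact Hausdorff spaces.
\end{enumerate}
In this model every product of such spaces is countably compact.
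\end{theorem}

Regularity cannot be dropped in (1); see Section~\ref{sec:consequences}. The theorem does not settle the problem for regular spaces of uncountable tightness. We derive it from the existence of the following object.

\begin{definition}\label{def:entangled}
Let $\langle J_\gamma\colon\gamma<\w_2\rangle$ be a $\sub^*$-decreasing sequence generating a free ultrafilter on $\w$. We call it an \emph{entangled tower} if the following holds. Whenever $S\sub\w_2$ is unbounded and $\vV_\gamma$, for $\gamma\in S$, is a countable family of infinite subsets of $J_\gamma$, there are an increasing sequence $\langle\gamma_\lambda\colon\lambda<\w_1\rangle$ in $S$ and infinite sets $A_i\sub\w$, $i\in\w$, such that:
\begin{quote}
if $B\cap A_i$ is infinite for infinitely many $i$, then, for all but countably many $\lambda$, the set $B\cap V$ is infinite for every $V\in\vV_{\gamma_\lambda}$.
\end{quote}
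\end{definition}

Theorem~\ref{thm:model} produces an entangled tower by ccc forcing, and Theorem~\ref{thm:limits} draws the topological conclusion. The latter is short and can be read independently.

The sets $A_i$ form a version of Rothberger's $(\w,\frakb)$-gap. To force them we must keep $\frakb=\w_1$ while diagonalizing a chain of ultrafilters. This goes back to Canjar \cite{Can88} and to Blass and Shelah \cite{BS89}. The difficulty at limit stages of cofinality $\w_1$ was treated, in a different setting, by Br\"auninger and Mildenberger \cite{BM23}. We need ultrafilters with an additional Ramsey property, because the sets $A_i$ must copy long pieces of arbitrary prescribed sets. Our norms on finite sets are in the spirit of Shelah \cite{She84}, and Lemma~\ref{lem:ramsey} is related to the partition theorems for products of finite sets in \cite{DLT04}. Lemma~\ref{lem:galvin} adapts the accept--reject method of \cite{GP73}. The use of a diamond sequence to preserve a property along the iteration resembles oracle forcing \cite[Chapter IV]{She98}. Apart from standard facts about forcing and the constructible universe, the proof is self-contained.

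\section{Preliminaries}

Regular spaces are assumed to be Hausdorff. ``Almost all'' means ``all but finitely many''. The ground model $\VV$ satisfies GCH, $\Diamond^*$, $\square_{\w_1}$ and $\Diamond(\{\delta<\w_2\colon\cf\delta=\w_1\})$. All of these hold in the constructible universe \cite{Dev84}. We write $\HH$ for $H(\w_1)^{\VV}$.

\subsection{The scale and its patterns}

Work in $\VV$. Fix a bijection $\pi\colon\w_1\to\HH$. Fix also countable sets $\mathcal A_\zeta\in\HH$ such that each $f\colon\w_1\to\w_1$ satisfies $f\rstr\zeta\in\mathcal A_\zeta$ for club many $\zeta$. By recursion on $\xi<\w_1$ we choose a model $M_\xi$, a partition $\Pi_\xi$ of $\w$ into finite intervals, and a sequence $\langle\Lambda^\xi_m\colon m\ge1\rangle$ of families of finite sets.

Elements of $\Pi_\xi$ are \emph{$\xi$-intervals}, and their minima are \emph{$\xi$-starts}. The $\xi$-interval containing $v$ is $I_\xi(v)$, and $s_\xi(v)=\min I_\xi(v)$. The first two requirements are as follows.
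\begin{enumerate}[(S1)]
\item $M_\xi$ is a countable elementary submodel of $\HH$ containing $\pi\rstr\xi$, $\mathcal A_\xi$, and the sequence of all objects chosen at earlier steps. For limit $\xi$ it also contains a chosen bijection $e_\xi$ from $\w$ onto $N_\xi=\bigcup_{\eta<\xi}M_\eta$.
\item $\Pi_0$ consists of singletons, and $\Pi_{\xi+1}$ is coarser than $\Pi_\xi$. For $\eta<\xi$, almost all $\xi$-starts are $\eta$-starts. If $\xi>0$ and $h\in M_\xi\cap\w^\w$, then $h(\min I)\le\max I$ for almost all $I\in\Pi_\xi$.
\end{enumerate}
Thus any finitely many of the partitions are nested beyond some point. We refer to this by saying \emph{far out}.

Let $G_\xi$ be the set of strictly increasing $g\in M_{\xi+1}\cap\w^\w$ with $g(0)\ge2$. For $g\in G_\xi$, the \emph{pattern} $L(\xi,g)$, of \emph{level} $\xi$, consists of all sets
\[
W=W_1\cup\dots\cup W_{g(n)}
\]
such that $W$ lies in a $(\xi+1)$-interval with minimum $n\ge g(0)$, and the $W_j$ are members of $\Lambda^\xi_{g(n)}$ lying in distinct $\xi$-intervals. We call $n$ the \emph{base} and the $W_j$ the \emph{blocks} of $W$. Write $L\preceq L'$ if every member of $L'$ contains a member of $L$. Let $\Pt$ be the family of singletons. The last requirement is:
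\begin{enumerate}[(S1),start=3]
\item $\Lambda^0_m=\Pt$ for all $m$. For $\xi>0$, the $\Lambda^\xi_m$ are patterns whose levels are nondecreasing and cofinal in $\xi$; if $\xi=\eta+1$, they all have level $\eta$. Each member of $\Lambda^\xi_{m+1}$ has a proper subset in $\Lambda^\xi_m$. Each pattern of level below $\xi$ is $\preceq$ some $\Lambda^\xi_m$.
\end{enumerate}

If $g\le g'$, then $L(\xi,g)\preceq L(\xi,g')$, and increasing $g(0)$ moves all members as far out as we wish. If $L$ has level below $\xi$, then every member of $L(\xi,g)$ lying sufficiently far out contains a member of $L$. Hence $\preceq$ is directed, and (S3) can be met at each step. Note that $M_{\xi+1}$ contains $\Pi_\xi$, $\Lambda^\xi$ and all patterns of level below $\xi$. By elementarity, a function in $\w^\w$ defined from such data is dominated by an element of $G_\xi$.

For $\xi>0$ and finite $W\sub\w$, let $\|W\|_\xi$ be the largest $m$ such that $W$ contains a member of $\Lambda^\xi_m$, or $0$ if there is none. Then $\|W\|_\xi\le|W|$. By induction on the level, no member of a pattern properly contains another member. So members of $\Lambda^\xi_m$ have norm exactly $m$.

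For limit $\zeta$ put $E_\zeta(m)=\{e_\zeta(j)\colon j<m\}$. If $\langle a_m\colon m\in\w\rangle\in M_{\zeta+1}$ is a sequence in $N_\zeta$, then some $g\in G_\zeta$ satisfies $a_m\in E_\zeta(g(m))$ for all $m$. We use this for $a_m=E_\zeta(m)$, for $a_m=\Lambda^\zeta_m$, and for their pair. For club many $\zeta$ we have $N_\zeta=\pi[\zeta]$ and $N_\zeta\cap\w_1=\zeta$. Consequently, for each $f\colon\HH\to\HH$ in $\VV$,
\begin{equation}\label{eq:guess}
f[N_\zeta]\sub N_\zeta\quad\text{and}\quad f\rstr N_\zeta\in M_\zeta\qquad\text{for club many }\zeta.
\end{equation}

In $\VV$ or in any extension, let $\hH$ be the family of subsets of $\w$ which contain a member of every pattern. Membership in $\hH$ is absolute and is unaffected by finite changes.

\begin{lemma}\label{lem:exist}
$\w\in\hH$, and $\|I\|_\eta\to\infty$ as $I$ runs through $\Pi_\eta$, for each $\eta>0$. If $\zeta>0$, $S\in M_{\zeta+1}$, and $\|S\cap I\|_\zeta\to\infty$ as $I$ runs through $\Pi_\zeta$, then $S\in\hH$.
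\end{lemma}
\begin{proof}
For the first assertion take $S=\w$ and $\zeta=0$. We show by induction on $\eta\ge\zeta$ that, for each $m$, almost every $\eta$-interval contains a member of $\Lambda^\eta_m$ inside $S$. Limit steps follow from nestedness. Assume the statement for $\eta$ and let $g\in G_\eta$. There is $h\in M_{\eta+1}$ such that $[n,h(n)]$ contains $g(n)$ many $\eta$-intervals in each of which $S$ has a member of $\Lambda^\eta_{g(n)}$. By (S2), almost every $(\eta+1)$-interval contains a member of $L(\eta,g)$ inside $S$.
\end{proof}

Let $\zeta>0$ and $g\in G_\zeta$. Say that $S'$ \emph{$g$-dominates} $S$ if $\|S\cap I\|_\zeta\ge g(m)$ implies $\|S'\cap I\|_\zeta\ge m$, for all $I\in\Pi_\zeta$ and all $m$.

\begin{lemma}\label{lem:subst}
For each pattern $L$ there is a pattern $L^*$ such that every set which $g$-dominates a member of $L^*$ contains a member of $L$. In particular, a set which $g$-dominates an element of $\hH$ belongs to $\hH$.
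\end{lemma}
\begin{proof}
We show by induction on $\eta\ge\zeta$ that, if $L$ has level at most $\eta$, then $L^*$ can be taken of level $\eta$, and the member of $L$ can be found in the $(\eta+1)$-interval of the given member of $L^*$. We may assume $L=L(\eta,f)$. For $\eta=\zeta$ take $L(\zeta,g\circ f)$.

Let $\eta>\zeta$. The inductive hypothesis applied to $\Lambda^\eta_m$ gives a pattern $L_m$ of some level $\eta_m<\eta$. Choose $h(m)$ so that each member of $\Lambda^\eta_{h(m)}$ contains a member of $L_m$ whose $(\eta_m+1)$-interval lies within one $\eta$-interval. We can take $h\in G_\eta$. Then $L(\eta,h\circ f)$ works: given a member with base $n$, the dominating set has a member of $\Lambda^\eta_{f(n)}$ in the $\eta$-interval of each block.
\end{proof}

\subsection{A Ramsey lemma}

A \emph{signature} is a finite set $\Sigma$ of \emph{tags}, each tag $\sigma$ having a \emph{scale} $\rho(\sigma)<\w_1$. A \emph{word} is a finite partial function $w$ from $\w$ to $\Sigma$ such that, for $v\in\dom w$, the interval $I_{\rho(w(v))}(v)$ contains no other point of $\dom w$. A set $T$ \emph{contains} $w$ if $\dom w\sub T$.

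A \emph{menu over $T$} assigns a point $\mu(\sigma,I)\in T\cap I$ to each tag $\sigma$ and each $\rho(\sigma)$-interval $I$ meeting $T$. Let $W\sub T$. A word $w$ \emph{follows $\mu$ on $W$} if, whenever $w(v)=\sigma$, the interval $I=I_{\rho(\sigma)}(v)$ meets $W$ and $v=\mu(\sigma,I)$. We say that $W$ \emph{secures} a set $Y$ \emph{over $T$} if every menu over $T$ is followed on $W$ by some word from $Y$. So we choose the intervals and tags, while an opponent chooses the points. Securing persists when $W$ is enlarged or $T$ is shrunk, and it depends only on the part of $T$ in the intervals meeting $W$.

Call $T$ \emph{homogeneous for $(L,Y)$} if either every member of $L$ inside $T$ secures $Y$ over $T$, or no member of $L$ inside $T$ contains a word from $Y$. Homogeneity passes to subsets. For a finite partial function $t$ put $Y/t=\{w\colon w\text{ is a word and }t\cup w\in Y\}$. Let $c(n)=(n+1)^{2n+2}$.

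\begin{lemma}\label{lem:ramsey}
Let $L$ be a pattern whose level is at least every scale in $\Sigma$, or let $L=\Pt$ and all scales be $0$. For each pattern $L'$ there is a pattern $L''$, whose level is the larger of the levels of $L$ and $L'$, with the following property. Given a member of $L''$ with base $n$ and at most $c(n)$ sets $Y$ of words, that member contains a member of $L'$ which is homogeneous for all the pairs $(L,Y)$.
\end{lemma}

Here $\Pt$ has level $-1$. Taking $L=\Pt$ and one-point words, we obtain a member of $L'$ which is contained in or disjoint from each of $c(n)$ given sets of points.

\begin{proof}
We may assume that $L'=L(\eta,f')$, with $\eta$ at least the level of $L$. We use induction on $\eta$ and take $L''=L(\eta,f'')$ for a large $f''\in G_\eta$. In particular $f''(0)$ is so large that the finitely many partitions involved are nested beyond it.

We apply the inductive hypothesis to blocks in the following form. For a given lower-level instance of the lemma and each $m$, there is $m''$ such that any member of $\Lambda^\eta_{m''}$, lying in an $\eta$-interval with minimum $n'$, can be shrunk to a member of $\Lambda^\eta_m$ that is homogeneous for $c(n')$ given sets. Indeed, choose $m''$ so that the block contains a member of the pattern supplied by the hypothesis, so far out that its base is at least $n'$. For $\eta=0$ the blocks are singletons and no shrinking is needed. All the bounds below are functions of $n$ belonging to $M_{\eta+1}$, so $f''$ can be chosen to dominate them.

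\emph{Case 1: $L$ has level below $\eta$.} Shrink every block to a member of $\Lambda^\eta_{f'(n)}$ homogeneous for all the given pairs. If there are at least $2^{c(n)}f'(n)$ blocks, then $f'(n)$ of them satisfy the same alternative for each $Y$. Their union is as required, since a member of $L$ inside it lies in one block.

\emph{Case 2: $L=L(\eta,f)$.} Put $\Lambda=\Lambda^\eta_{f(n)}$. As $n$ is large, the level of $\Lambda$ is at least every scale in $\Sigma$ that is smaller than $\eta$. Choose $M$ so that each colouring of the $f(n)$-element subsets of $\{1,\dots,M\}$ with $2^{c(n)}$ colours has a homogeneous set of size $f'(n)$. Discard the first $c(n)+M+|\Sigma|$ blocks and keep the next $M$. We shrink them, from the last to the first, to members $C_M,\dots,C_1$ of $\Lambda^\eta_{f'(n)}$.

Let $B$ be a set of indices of blocks already shrunk, and let $t$ be a finite partial function into $\Sigma$ with domain below their $\eta$-intervals. Consider all unions $\bigcup_{l\in B}W_l$ with $W_l\in\Lambda$ and $W_l\sub C_l$. Say that $(t,B)$ \emph{wins} $Y$ if every such union secures $Y/t$ over $\bigcup_{l\in B}C_l$. Say that it \emph{loses} $Y$ if no such union contains a word from $Y/t$. We arrange that one of these always holds. This is clear for $B=\emptyset$.

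Suppose block $l$ is next, and let $I$ be its $\eta$-interval, with minimum $n'$. For each given $Y$, each $B\sub\{l+1,\dots,M\}$ and each $t$ with $\dom t\sub n'$, let
\[
Y'=\{w\colon w\text{ is a word in }I\text{ and }(t\cup w,B)\text{ wins }Y\}.
\]
There are at most $c(n')$ quadruples $(Y,B,t,\sigma)$ with $\sigma\in\Sigma$. Two applications of the inductive hypothesis give $C_l$ such that, for every $Y'$:
\begin{enumerate}[(i)]
\item for each tag $\sigma$ of scale $\eta$, either all or none of the words $\{(u,\sigma)\}$, $u\in C_l$, belong to $Y'$;
\item $C_l$ is homogeneous for $(\Lambda,Y')$ with respect to the tags of scale below $\eta$.
\end{enumerate}
If the first alternative holds in (ii), or in (i) for some $\sigma$, then $(t,B\cup\{l\})$ wins $Y$: we concatenate words lying in different $\eta$-intervals. Otherwise, a word contained in some $W_l$ either is a single point with a tag of scale $\eta$ or uses only smaller scales. In both cases it is not in $Y'$, so $(t,B\cup\{l\})$ loses $Y$.

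Finally, colour each $B$ of size $f(n)$ by the set of those $Y$ which $(\emptyset,B)$ wins. The union of the $C_l$ over a homogeneous set of $f'(n)$ indices is the required member of $L'$.
\end{proof}

The preceding two lemmas are statements about finite sets, so they remain true in all extensions.

\begin{lemma}\label{lem:coideal}
If $S_0\cup S_1\in\hH$, then $S_0\in\hH$ or $S_1\in\hH$. If $S\in\hH$ and the level of $L$ is at least every scale in $\Sigma$, then for each $Y$ some subset of $S$ in $\hH$ is homogeneous for $(L,Y)$.
\end{lemma}
\begin{proof}
The first assertion follows from directedness and Lemma~\ref{lem:ramsey} for $\Pt$. For the second, let $\eta$ be the level of $L$. In each $(\eta+1)$-interval $P$ far out, choose a homogeneous subset of $S\cap P$ of largest $(\eta+1)$-norm. By Lemmas~\ref{lem:ramsey} and~\ref{lem:subst}, the union of these sets is in $\hH$. Split it into two parts according to which alternative holds. Both parts are homogeneous, and one is in $\hH$.
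\end{proof}

We shall often use that, for $S\sub\w$, $\zeta>0$ and $g\in G_\zeta$,
\begin{equation}\label{eq:small}
\big\{v\in S\colon\ \|S\cap I_\zeta(v)\|_\zeta<g(s_{\zeta+1}(v))\big\}\notin\hH,
\end{equation}
because this set contains no member of $L(\zeta,g)$.

\begin{lemma}\label{lem:monotone}
Let $S\in\hH$, $\zeta>0$, $g\in G_\zeta$ and $k\in\w$. Every pattern has a member $W$ with the following property. If $I_1<\dots<I_r$ are the $\zeta$-intervals meeting $W$, then $\min I_1\ge k$ and there are $k\le m_1\le\dots\le m_r$ such that
\[
\|W\cap I_l\|_\zeta\le m_l\qquad\text{and}\qquad g(m_l)\le\|S\cap I_l\|_\zeta\qquad(l\le r).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:subst} there is $S_1\sub S$ in $\hH$ such that $g(\|S_1\cap I\|_\zeta)\le\|S\cap I\|_\zeta$ for each $\zeta$-interval $I$ meeting $S_1$. In each $(\zeta+1)$-interval keep a member of $\Lambda^{\zeta+1}_m$ inside $S_1$, with $m$ largest possible, if there is one. The union $S_2$ is in $\hH$ by the same lemma.

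Within one $(\zeta+1)$-interval, the blocks of $S_2$ have equal $\zeta$-norms, which are at least the base. The base, in turn, is at least the size of any earlier block. So the norms of the blocks are nondecreasing and tend to infinity. Take $W\sub S_2$ sufficiently far out and put $m_l=\|S_2\cap I_l\|_\zeta$.
\end{proof}

\subsection{Stable models}

In the rest of this section, a \emph{model} is an extension of $\VV$ by a ccc poset of size at most $\w_1$. Such a model satisfies CH. Its clubs in $\w_1$ contain clubs from $\VV$, and its functions from $\HH$ to $\w_1$ are dominated by functions from $\VV$. Families with subscript $a$ are indexed by $\HH$. If a family is specified only on part of $\HH$, its remaining entries are understood to be trivial.

\begin{definition}
Let $\langle h_a\rangle$ be a family in $\w^\w$ and let $\zeta$ be a limit ordinal. A set $S$ \emph{fits} the family \emph{at $\zeta$} if
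\[
h_a(\min I)\le\max I\qquad\text{whenever }I\in\Pi_\zeta\text{ and }a\in E_\zeta(\|S\cap I\|_\zeta).
\]
A model is \emph{stable} if, for every such family and club many $\zeta$, some element of $\hH$ fits the family at $\zeta$.
\end{definition}

\begin{lemma}\label{lem:fit}
If every pattern has a member fitting $\langle h_a\rangle$ at $\zeta$, then some element of $\hH$ fits it at $\zeta$. The model $\VV$ is stable.
\end{lemma}
\begin{proof}
In each $\zeta$-interval take a fitting subset of largest norm. The union fits, and it $g$-dominates every fitting set, for any $g\in G_\zeta$. Lemma~\ref{lem:subst} gives the first assertion.

Let $\langle h_a\rangle\in\VV$. By \eqref{eq:guess}, for club many $\zeta$ the function $h(n)=\max\{h_a(n)\colon a\in E_\zeta(n)\}$ belongs to $M_\zeta$. Hence $h(\min I)\le\max I$ for almost all $I\in\Pi_\zeta$. In each such $I$ take a subset of norm $\min(\|I\|_\zeta,\min I)$. The union fits and can be chosen in $M_{\zeta+1}$. It is in $\hH$ by Lemma~\ref{lem:exist}.
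\end{proof}

A set $Z$ is \emph{calibrated} to a family $\langle T_a\rangle$ of subsets of $\w$ \emph{at $\zeta$} if $Z\cap I\sub T_a$ whenever $I\in\Pi_\zeta$ and $a\in E_\zeta(\|Z\cap I\|_\zeta)$. There is a canonical calibrated set. In each $I$, take the first subset of $I\cap\bigcap_{a\in E_\zeta(m)}T_a$ of norm exactly $m$, where $m$ is largest possible. This set is defined absolutely from $\langle T_a\colon a\in N_\zeta\rangle$.

\begin{lemma}\label{lem:calibrate}
In a stable model, suppose all finite intersections of the sets $T_a$ are in $\hH$. Then for club many $\zeta$ the canonical calibrated set $Z$ satisfies $Z\cap\bigcap_{a\in b}T_a\in\hH$ for all finite $b\sub N_\zeta$. Moreover, every decreasing $\w$-sequence in $\hH$ has a pseudointersection in $\hH$.
\end{lemma}
\begin{proof}
For a finite $b\sub\HH$ and a pattern $L$, choose $h_{(b,L)}(n)$ so that $[n,h_{(b,L)}(n)]$ contains a member of $L$ inside $\bigcap_{a\in b}T_a$. Suppose $S\in\hH$ fits this family at $\zeta$. Take $g\in G_\zeta$ with $(E_\zeta(m),\Lambda^\zeta_m)\in E_\zeta(g(m))$. Then $Z$ $g$-dominates $S$, so $Z\in\hH$.

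By \eqref{eq:small} and Lemma~\ref{lem:coideal}, the set of $v\in Z$ with $\|Z\cap I_\zeta(v)\|_\zeta\ge s_{\zeta+1}(v)$ is in $\hH$. It is almost contained in every $T_a$ with $a\in N_\zeta$. This proves both assertions.
\end{proof}

\subsection{Good ultrafilters}

\begin{definition}
An ultrafilter $\uU\sub\hH$ in a model is \emph{good} if it has the following properties.
\begin{enumerate}[(G1)]
\item For every signature, every pattern $L$ of level at least its scales, and every $Y$, some $T\in\uU$ is homogeneous for $(L,Y)$.
\item For every limit $\zeta$, $g\in G_\zeta$ and $T\in\uU$, there is $T'\sub T$ in $\uU$ such that each nonempty $T'\cap I$, $I\in\Pi_\zeta$, is a member of $\Lambda^\zeta_m$ for some $m$ with $g(m)\le\|T\cap I\|_\zeta$.
\item There are sets $Z_\zeta\in\uU$, $\zeta<\w_1$, such that for every family $\langle T_a\rangle$ in $\uU$, for club many $\zeta$ there is $g\in G_\zeta$ satisfying
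\[
\|Z_\zeta\cap I\|_\zeta\ge g(m)\ \Longrightarrow\ Z_\zeta\cap I\sub\bigcap_{a\in E_\zeta(m)}T_a\qquad(I\in\Pi_\zeta,\ m\in\w).
\]
\end{enumerate}
\end{definition}

Call a family $\langle X_a\rangle$ in $\uU$ \emph{universal} if every family in $\uU$ has the form $\langle X_{f(a)}\rangle$ for some $f\in\VV$. By \eqref{eq:guess}, condition (G3) holds as soon as $\uU$ contains, for club many $\zeta$, a set calibrated at $\zeta$ to one fixed universal family.

Universal families exist. In $\VV$, enumerate the nice names for subsets of $\w$ by $\HH$, and let $X_a$ be the value of the $a$-th name. Put $X^\uU_a=X_a$ if $X_a\in\uU$, and $X^\uU_a=\w$ otherwise. Then $\langle X_a^\uU\rangle$ is universal.

\begin{lemma}\label{lem:good}
In a stable model, every countable family whose finite intersections are in $\hH$ extends to a good ultrafilter.
\end{lemma}
\begin{proof}
We build a continuous increasing chain of countable families $\fF_\zeta\sub\hH$, $\zeta<\w_1$, closed under finite intersections and starting with the given sets. By CH we can list all subsets of $\w$ and all instances of (G1) and (G2), each uncountably often.

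At a limit step $\zeta$, first consider the family $\langle X_a\rangle$ with the sets outside $\fF_\zeta$ replaced by $\w$. If some set is calibrated to it at $\zeta$ and meets each member of $\fF_\zeta$ in an element of $\hH$, add such a set.

Next, at every step, take a pseudointersection $S\in\hH$ of the current family, using Lemma~\ref{lem:calibrate}, and treat the $\zeta$-th item. A subset of $\w$ or its complement can be added by Lemma~\ref{lem:coideal}. The same lemma gives a subset of $S$ for an instance of (G1). For an instance $(\zeta',g,T)$ of (G2) with $T$ already present, choose in each $\zeta'$-interval $I$ a member of $\Lambda^{\zeta'}_m$ inside $S\cap T\cap I$, with $m\ge1$ largest such that $g(m)\le\|S\cap T\cap I\|_{\zeta'}$, if there is such an $m$. The union is in $\hH$ by Lemma~\ref{lem:subst}; add it.

Let $\uU=\bigcup_\zeta\fF_\zeta$. For club many $\zeta$ we have $\fF_\zeta=\uU\cap\{X_a\colon a\in N_\zeta\}$. Lemma~\ref{lem:calibrate}, applied to $\langle X^\uU_a\rangle$, shows that a calibrated set was added at club many steps. So (G3) holds.
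\end{proof}

\begin{lemma}\label{lem:rates}
Let $\uU$ be good, with sets $Z_\zeta$ as in (G3).
\begin{enumerate}[(a)]
\item If $T_n\in\uU$ for $n\in\w$, then $\{v\colon v\in T_n\text{ for all }n\le s_\xi(v)\}\in\uU$ for all sufficiently large $\xi<\w_1$.
\item Let $T_{a,n}\in\uU$ and let $L_{a,n}$ be patterns, for $a\in\HH$ and $n\in\w$. For club many $\zeta$ there is $g\in G_\zeta$ with the following property. If $I\in\Pi_\zeta$, $n=\min I$, $W\sub Z_\zeta\cap I$, $\|W\|_\zeta\ge g(m)$ and $a\in E_\zeta(m)$, then $Z_\zeta\cap I\sub T_{a,n}$ and $W$ contains a member of $L_{a,n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $\zeta$ and $g$ from (G3) for the family $\langle T_n\rangle$, and $h\in G_\zeta$ with $\{0,\dots,n\}\sub E_\zeta(h(n))$. By \eqref{eq:small}, $\uU$-many $v\in Z_\zeta$ satisfy $\|Z_\zeta\cap I_\zeta(v)\|_\zeta\ge g(h(s_{\zeta+1}(v)))$. Thus every $\xi>\zeta$ works.

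(b) There is a map $a\mapsto L_a$ in $\VV$ such that the level of the pattern $L_a$ exceeds the levels of all the $L_{a,n}$. Remove finite sets from the $T_{a,n}$ so that each member of $L_a$ inside $T_{a,n}$ contains a member of $L_{a,n}$. By (a), there is a map $a\mapsto\xi(a)$ in $\VV$ such that
\[
T_a=\{v\colon v\in T_{a,n}\text{ for all }n\le s_{\xi(a)}(v)\}\in\uU.
\]
For club many $\zeta$, (G3) holds for $\langle T_a\rangle$, \eqref{eq:guess} holds for $a\mapsto(L_a,\xi(a))$, and $N_\zeta\cap\w_1=\zeta$. Enlarge the function $g$ from (G3), within $G_\zeta$, so that for $a\in E_\zeta(m)$ we have $L_a\preceq\Lambda^\zeta_{g(m)}$ and every $\zeta$-interval with at least $g(m)$ points begins at a $\xi(a)$-start. Under the hypotheses of (b), each $v\in Z_\zeta\cap I$ then lies in $T_a$ and satisfies $s_{\xi(a)}(v)\ge n$. Both conclusions follow.
\end{proof}

\begin{lemma}\label{lem:galvin}
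Let $\uU$ be good, and suppose that every element of $\uU$ contains a word from $Y$. Then there are $T\in\uU$ and a pattern $L$ such that every member of $L$ inside $T$ secures $Y$ over $T$.
\end{lemma}
\begin{proof}
Call a set \emph{secured} if the conclusion holds for it. Let $\mathsf A$ be the set of finite partial functions $t$ for which $Y/t$ is secured. Then $Y\sub\mathsf A$, and we must show that $\emptyset\in\mathsf A$.

We first check that, if $\mathsf A/t$ is secured, say by $(T,L)$, then $t\in\mathsf A$. For each $n$ choose $(T_n,L_n)$ securing $Y/t'$ for all the finitely many $t'\in\mathsf A$ with $\dom t'\sub n$. By Lemma~\ref{lem:rates}(b) there are $\zeta$, above the scales and the level of $L$, and $k$, such that the following holds. If $W\sub Z_\zeta\cap I$ has $\zeta$-norm at least $k$, then $Z_\zeta\cap I\sub T_{\min I}$, and $W$ contains members of $L$ and of $L_{\min I}$.

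Take $g\in G_\zeta$ with $g(0)\ge k$ large enough to be beyond $\dom t$ and far out. Consider a member of $L(\zeta,g)$ inside $T\cap Z_\zeta$ and a menu over $T\cap Z_\zeta$. The first block provides a word $w_1$ following the menu with $t\cup w_1\in\mathsf A$. The second block then provides a word $w_2$ following the menu with $t\cup w_1\cup w_2\in Y$. These words lie in different $\zeta$-intervals, so $w_1\cup w_2$ is a word. Hence $t\in\mathsf A$.

Suppose now that $\emptyset\notin\mathsf A$. Let $L$ have level at least the scales. By (G1) and the preceding paragraphs, for each $n$ there is $T_{L,n}\in\uU$ in which no member of $L$ contains a word from $\mathsf A/t$, for any $t\notin\mathsf A$ with $\dom t\sub n$. Lemma~\ref{lem:rates}(b) gives $\zeta$ above the scales and $g\in G_\zeta$ such that
\[
\|Z_\zeta\cap I\|_\zeta\ge g(m)\ \Longrightarrow\ Z_\zeta\cap I\sub T_{\Lambda^\zeta_m,\min I}.
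\]
By (G2) there is $T\in\uU$ such that every nonempty $T\cap I$ is a member of some $\Lambda^\zeta_m$ and is contained in $T_{\Lambda^\zeta_m,\min I}$. By \eqref{eq:small} we may assume that all these $\Lambda^\zeta_m$ have level at least the scales. If $T$ contains a word $w$, induction along $\Pi_\zeta$ gives $w\rstr\min I\notin\mathsf A$ for every $I$. Thus $w\notin Y$, contrary to the hypothesis.
\end{proof}

\section{The model}

\begin{theorem}\label{thm:model}
In some ccc extension of $\VV$, $\frakc=\w_2$ and there is an entangled tower.
\end{theorem}

We describe a single step of the iteration, then the limit steps, and then the iteration itself. Given an ultrafilter $\uU$, call $V\sub\w$ \emph{$\rho$-large} if $\{v\colon V\cap I_\rho(v)\ne\emptyset\}\in\uU$. If $\uU$ is good, then each infinite $V$ is $\rho$-large for all sufficiently large $\rho$. To see this, apply Lemma~\ref{lem:rates}(a) to $T_n=\w\sm\min(V\sm n)$.

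\subsection{A single step}

Work in a model with a good ultrafilter $\uU$ and sets $Z_\zeta$ as in (G3). A \emph{task} consists of an ordinal $\rho<\w_1$ and sets $V_\xi\sub T_\xi$, for $\rho<\xi<\w_1$, such that:
\begin{itemize}
\item $\langle T_\xi\rangle$ is $\sub^*$-decreasing and generates $\uU$;
\item $T_\xi\sub^*Z_\zeta$ whenever $\zeta\le\xi$;
\item every $V_\xi$ is $\rho$-large.
\end{itemize}
Let $R_\xi$ be the set of pairs $(i,u)\in\w\times\w$ satisfying
\[
i<s_\xi(u)\ \Rightarrow\ u\in T_\xi\qquad\text{and}\qquad s_{\xi+1}(u)\le i<s_\xi(u)\ \Rightarrow\ u\in V_\xi.
\]

For each nonempty finite $F\sub(\rho,\w_1)$ there is $J^F\in\uU$ such that
\begin{equation}\label{eq:supply}
\parbox{0.82\linewidth}{for every $\rho$-interval $I$ meeting $J^F$ and every $i$, some $u\in I\cap T_{\min F}$ satisfies $(i,u)\in R_\xi$ for all $\xi\in F$.}
\end{equation}
Indeed, let $J^F$ consist of the points of $\bigcap_{\xi\in F}T_\xi$ which are sufficiently far out and whose $\rho$-interval meets every $V_\xi$, $\xi\in F$. On such an interval $I$, the functions $s_\xi$ and $s_{\xi+1}$ are constant, and $s_{\xi+1}\le i<s_\xi$ holds for at most one $\xi\in F$. If there is such a $\xi$, take $u\in V_\xi\cap I$. The smaller elements $\xi'$ of $F$ then require only $u\in T_{\xi'}$, and the larger ones require nothing. If there is no such $\xi$, take $u\in J^F\cap I$.

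The poset $\QQ$ consists of quadruples $p=(t_p,n_p,J_p,F_p)$, where $J_p\in\uU$, $F_p$ is a finite subset of $(\rho,\w_1)$, and $t_p$ is a partial function from the integer $n_p$ to $\{*\}\cup\w$. Whenever $t_p(u)=i\in\w$, we require that $i\le u$, that $I_\rho(u)\sub n_p$, and that $I_\rho(u)\cap\dom t_p=\{u\}$. We call $n_p$ the \emph{height} of $p$.

Put $q\le p$ if $n_q\ge n_p$, $t_q\rstr n_p=t_p$, $J_q\sub J_p$, $F_q\supseteq F_p$, and every $u\in\dom t_q\sm n_p$ satisfies:
\begin{itemize}
\item if $t_q(u)=*$, then $u\in J_p$;
\item if $t_q(u)=i\in\w$, then $(i,u)\in R_\xi$ for all $\xi\in F_p$.
\end{itemize}
We also allow the \emph{empty task}, for which only the value $*$ is used and $F_p=\emptyset$. Conditions with the same $t_p$ and $n_p$ are compatible, so $\QQ$ is $\sigma$-centered. It has size $\w_1$.

Let $t$ be the union of the $t_p$ in the generic filter. By density, $J=t^{-1}(*)$ belongs to $\hH$ and is a pseudointersection of $\uU$. For a nonempty task, \eqref{eq:supply} shows that the sets $A_i=t^{-1}(i)$ are infinite. Moreover,
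\begin{equation}\label{eq:array}
\text{for each }\xi>\rho,\text{ almost all pairs }(i,u)\text{ with }u\in A_i\text{ belong to }R_\xi.
\end{equation}

\begin{lemma}\label{lem:step}
The extension by $\QQ$ is stable.
\end{lemma}
\begin{proof}
We treat a nonempty task. For the empty task, omit all references to $\rho$, $F$ and numerical tags. Let $\langle\dot h_a\rangle$ be names for elements of $\w^\w$. For each $a$ and $n$ fix a maximal antichain deciding $\dot h_a(n)$, and enumerate the union of these antichains over $n$ as $\langle r_{a,k}\colon k\in\w\rangle$.

For finite $b\sub\HH$, call $p$ \emph{$b$-small} if there is $R\sub\{r_{a,k}\colon a\in b,\ k<n_p\}$ such that $J_p=\bigcap_{r\in R}J_r$, and $F_p$ is the union of $\bigcup_{r\in R}F_r$ with a subset of $b$. The empty intersection is $\w$. There are finitely many $b$-small conditions of each height. Smallness persists when $b$ or the height is increased.

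Fix a $b$-small condition $p$ of height $n$. Use the tags $*$ and $\dagger$ of scale $0$, and the tags $0,\dots,n-1$ of scale $\rho$. For $q\le p$, let $w_q$ be the restriction of $t_q$ to those points $u\ge n$ whose value is $*$ or is less than $n$. This is a word. Let $Y(b,p)$ consist of the words $w_q\cup\{(v,\dagger)\}$ such that $q\le p$ is $b$-small, $n_q\le v$, and $q$ forces $\dot h_a(n)\le v$ for all $a\in b$.

\smallskip
\emph{Claim. Every $T\in\uU$ contains a word from $Y(b,p)$.}

Choose $\xi$ with $T_\xi\sub^*T$, and $n'\ge n$ such that $T_\xi\sm n'\sub T$ and $s_\xi(n')\ge n$. Take
\[
q'\le(t_p,\ n',\ J_p\cap T,\ F_p\cup\{\xi\})
\]
lying, for each $a\in b$, below a member $r_a$ of the antichain deciding $\dot h_a(n)$. Then $T$ contains $w_{q'}$: a new point $u$ with value $i<n\le s_\xi(u)$ lies in $T_\xi$. Define $q$ by $t_q=t_{q'}$, $J_q=J_p\cap\bigcap_aJ_{r_a}$ and $F_q=F_p\cup\bigcup_aF_{r_a}$, with height large enough to make it $b$-small. Then $q$ extends $p$ and every $r_a$. Adding a large $v\in T$ with tag $\dagger$ proves the claim.

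\smallskip
By Lemma~\ref{lem:galvin}, there are $T_{b,n}\in\uU$ and patterns $L_{b,n}$ such that each member of $L_{b,n}$ inside $T_{b,n}$ secures $Y(b,p)$ over $T_{b,n}$, for every $b$-small $p$ of height $n$. Let $\zeta>\rho$ belong to the club given by Lemma~\ref{lem:rates}(b) for these families. There is then $g\in G_\zeta$ such that, whenever $I\in\Pi_\zeta$, $W\sub Z_\zeta\cap I$ and $\|W\|_\zeta\ge g(m)$,
\begin{equation}\label{eq:ready}
Z_\zeta\cap I\sub T_{E_\zeta(m),\min I}\quad\text{and}\quad W\text{ contains a member of }L_{E_\zeta(m),\min I}.
\end{equation}
By Lemma~\ref{lem:fit}, it suffices to show, for each condition $p$ and each pattern $L$, that an extension of $p$ forces some member of $L$ to fit $\langle\dot h_a\rangle$ at $\zeta$.

Put $F^0=F_p\cap\zeta$ and $F^1=F_p\sm\zeta$. We may assume $F^1\ne\emptyset$. Let $S=J_p\cap J^{F^1}\cap Z_\zeta$. Choose $k\ge n_p$ such that $F^0\sub E_\zeta(k)$, $T_{\min F^1}\sm k\sub Z_\zeta$, and the partitions with indices in $F^1\cup\{\rho,\zeta\}$ are nested beyond $k$. Lemma~\ref{lem:monotone} gives $W\in L$, intervals $I_1<\dots<I_r$ and numbers $m_1\le\dots\le m_r$. Put $b_l=E_\zeta(m_l)$.

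For a condition $q$ write $q^+=(t_q,n_q,J_q\cap J_p,F_q\cup F^1)$. Start with $p_0=(t_p,n_p,\w,F^0)$. It is $b_1$-small, and $p_0^+=p$. We construct $b_l$-small conditions $p_l$ of height at most $\max I_l$ such that $p_l^+\le p_{l-1}^+$ and
\[
p_l\Vdash\dot h_a(\min I_l)\le\max I_l\qquad\text{for all }a\in b_l.
\]

Given $p_{l-1}$, raise its height to $n=\min I_l$, obtaining a $b_l$-small condition $p'$. By \eqref{eq:ready}, $S\cap I_l$ contains a member $W_l$ of $L_{b_l,n}$, and $Z_\zeta\cap I_l\sub T_{b_l,n}$. Choose a menu over $T_{b_l,n}$ which, for each tag $i<n$ and each $\rho$-interval meeting $W_l$, offers a point given by \eqref{eq:supply} for $F^1$. This is possible because such points lie in $T_{\min F^1}\cap I_l\sub Z_\zeta\cap I_l$.

Some word $w_q\cup\{(v,\dagger)\}\in Y(b_l,p')$ follows this menu on $W_l$. Put $p_l=q$. Since $v\in W_l$, the height and the forced values are at most $\max I_l$. To see that $p_l^+\le p_{l-1}^+$, consider a new point $u$ of $q$; it lies in $I_l$.
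\begin{itemize}
\item If its value is $*$, then $u\in W_l\sub J_p$.
\item If its value is $i<n$, then $u$ comes from the menu, so $(i,u)\in R_\xi$ for $\xi\in F^1$.
\item If its value is $i\ge n$, then $i\ge s_\zeta(u)\ge s_\xi(u)$ for $\xi\in F^1$, so again $(i,u)\in R_\xi$.
\end{itemize}
The remaining requirements hold because $q\le p'$.

Finally $p_r^+\le p$. Since $\|W\cap I_l\|_\zeta\le m_l$ for each $l$, this condition forces that $W$ fits.
\end{proof}

\subsection{Limit steps}

Consider a finite support iteration $\langle\PP_\alpha\rangle$ of ccc posets of size $\w_1$, and write $\VV_\alpha$ for the extension by $\PP_\alpha$.

\begin{lemma}\label{lem:limit}
If $\delta<\w_2$ is a limit ordinal and $\VV_\alpha$ is stable for all $\alpha<\delta$, then $\VV_\delta$ is stable.
\end{lemma}
\begin{proof}
Let $\langle\dot h_a\rangle$ be nice $\PP_\delta$-names. Consider finite sequences
\[
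\tau=\langle(b_1,n_1),\dots,(b_r,n_r)\rangle,
\]
where $b_1\sub\dots\sub b_r$ are finite subsets of $\HH$ and $n_1<\dots<n_r$. In $\VV_\alpha$, for $\alpha<\delta$, choose conditions $q^\alpha_\tau$ in the quotient of $\PP_\delta$, decreasing as $\tau$ is extended, such that $q_\tau^\alpha$ decides $\dot h_a(n_r)$ for all $a\in b_r$. Only finitely many $\tau$ end with a given pair $(b,n)$. Let $h^\alpha_b(n)$ bound the values decided in this way by these $\tau$. There is a club $K_\alpha\in\VV$ such that, for $\zeta\in K_\alpha$, it is forced that an element of $\hH$ fits $\langle h^\alpha_b\rangle$ at $\zeta$.

Let $\langle\alpha_i\colon i<\cf\delta\rangle$ be increasing, continuous and cofinal in $\delta$. If $\cf\delta=\w$, take $\zeta\in\bigcap_iK_{\alpha_i}$ and put $\beta=\delta$. If $\cf\delta=\w_1$, put $\beta=\alpha_\zeta$, where $\zeta$ is one of the club many limit ordinals with these properties:
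\begin{itemize}
\item $\zeta\in K_{\alpha_i}$ for all $i<\zeta$;
\item $\dot h_a$ is a $\PP_\beta$-name for all $a\in N_\zeta$;
\item $q_\tau^{\alpha_i}$ is forced to lie in $\PP_\beta$ for all $i<\zeta$ and $\tau\in N_\zeta$.
\end{itemize}

Let $p\in\PP_\beta$ and let $L$ be a pattern. Choose $\alpha=\alpha_i<\beta$ with $p\in\PP_\alpha$, and work in $\VV_\alpha$ below $p$. Apply Lemma~\ref{lem:monotone} to a set in $\hH$ fitting $\langle h_b^\alpha\rangle$ at $\zeta$, and to $g\in G_\zeta$ with $E_\zeta(m)\in E_\zeta(g(m))$. We obtain $W\in L$, intervals $I_l$ and numbers $m_l$ with $h^\alpha_{E_\zeta(m_l)}(\min I_l)\le\max I_l$. For $\tau=\langle(E_\zeta(m_l),\min I_l)\colon l\le r\rangle$, the condition $q^\alpha_\tau\in\PP_\beta$ forces that $W$ fits $\langle\dot h_a\rangle$ at $\zeta$. Density and Lemma~\ref{lem:fit} finish the proof.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
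Fix a $\square_{\w_1}$-sequence $\langle C_\alpha\rangle$. Thus, for limit $\alpha<\w_2$, the set $C_\alpha$ is club in $\alpha$ and has order type at most $\w_1$. Also $C_\beta=C_\alpha\cap\beta$ for every limit point $\beta<\alpha$ of $C_\alpha$. Let $c_\alpha$ be its increasing enumeration.

Write $H(\w_2)$ as a continuous increasing union of sets $H_\delta$ of size $\w_1$. Fix $D_\delta\sub H_\delta$ such that every $X\sub H(\w_2)$ satisfies $X\cap H_\delta=D_\delta$ for stationarily many $\delta$ of cofinality $\w_1$.

We define a finite support iteration of length $\w_2$, contained in $H(\w_2)$. In $\VV_\alpha$ we choose a good ultrafilter $\uU_\alpha$ containing $J_\beta$ for all $\beta<\alpha$. We then force with $\QQ$ for $\uU_\alpha$ and a task, and let $J_\alpha\in\hH$ be the generic pseudointersection. It follows that the $\uU_\alpha$ increase and that the $J_\alpha$ form a $\sub^*$-decreasing sequence. Every $\VV_\alpha$ with $\alpha<\w_2$ is stable, by Lemmas~\ref{lem:fit}, \ref{lem:step} and~\ref{lem:limit}. Let $\langle X^\alpha_a\rangle$ be the universal family for $\uU_\alpha$ obtained from an enumeration in $\VV$ of the nice $\PP_\alpha$-names.

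\smallskip
\emph{The ultrafilters.} If $\alpha$ is zero or a successor, use Lemma~\ref{lem:good}. For limit $\alpha$ define
\[
Y^\alpha_{(\xi,a)}=X_a^{c_\alpha(\xi)}\qquad(\xi\in\dom c_\alpha,\ a\in\HH),
\]
with all other entries equal to $\w$.

Suppose $\cf\alpha=\w$, and let $\zeta$ be the order type of $C_\alpha$. If in $\VV_\alpha$ some $Z$ is calibrated to $Y^\alpha$ at $\zeta$ and satisfies $Z\cap J_\beta\in\hH$ for all $\beta<\alpha$, fix one. Use Lemma~\ref{lem:good} to choose $\uU_\alpha$ containing all the $J_\beta$, and also $Z$ if it exists.

Suppose $\cf\delta=\w_1$. Put $\uU_\delta=\bigcup_{\beta<\delta}\uU_\beta$. Every real of $\VV_\delta$ appears at an earlier stage, so this is an ultrafilter satisfying (G1) and (G2). The family $Y^\delta$ is universal for it. For club many $\zeta$, with $\beta=c_\delta(\zeta)$, the following hold:
\begin{itemize}
\item $Y^\delta\rstr N_\zeta=Y^\beta\rstr N_\zeta$;
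\item each $J_{c_\delta(\xi)}$ with $\xi<\zeta$ occurs in this restricted family;
\item Lemma~\ref{lem:calibrate} holds in $\VV_\delta$ for $Y^\delta$ at $\zeta$.
\end{itemize}
The canonical calibrated set then belongs to $\VV_\beta$, and it meets each $J_\gamma$, $\gamma<\beta$, in an element of $\hH$. So a calibrated set was put into $\uU_\beta$. Thus $\uU_\delta$ satisfies (G3) and is good.

\smallskip
\emph{The tasks.} We use the empty task except in the following situation. Suppose $\cf\delta=\w_1$ and $D_\delta$ is a $\PP_\delta$-name whose value is
\[
\{(\gamma,k,n)\colon\gamma\in S',\ k\in\w,\ n\in V_{\gamma,k}\},
\]
where $S'$ is cofinal in $\delta$, $V_{\gamma,k}\sub J_\gamma$, and there is $\rho$ such that all the $V_{\gamma,k}$ are $\rho$-large for $\uU_\delta$. Let $\langle Z_\zeta\rangle$ witness (G3) for $\uU_\delta$. Choose an increasing sequence $\langle\gamma_\lambda\colon\lambda<\w_1\rangle$ in $S'$, cofinal in $\delta$, such that $Z_\zeta\in\VV_{\gamma_\lambda}$ for all $\zeta<\w\lambda+\w$. For $\xi=\w\lambda+k>\rho$ put
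\[
T_\xi=J_{\gamma_\lambda},\qquad V_\xi=V_{\gamma_\lambda,k}.
\]
This is a task, and we use it at stage $\delta$.

\smallskip
\emph{The final model.} Here $\frakc=\w_2$, and the $J_\gamma$ generate the ultrafilter $\uU=\bigcup_\alpha\uU_\alpha$. Each countable set of reals lies in an intermediate model. Hence Lemma~\ref{lem:rates}(a) holds for $\uU$, and each countable family of infinite sets is $\rho$-large for a common $\rho$.

Let $S$ and $\vV_\gamma$ be as in Definition~\ref{def:entangled}. We may assume that $\vV_\gamma=\{V_{\gamma,k}\colon k\in\w\}$ is nonempty and, after shrinking $S$, that a single $\rho$ works for all these sets. Take a nice name for $\{(\gamma,k,n)\colon\gamma\in S,\ n\in V_{\gamma,k}\}$. For all $\delta$ of cofinality $\w_1$ in some ground model club, its intersection with $H_\delta$ is a $\PP_\delta$-name for the part below $\delta$, and $S\cap\delta$ is cofinal in $\delta$. At some such $\delta$ this intersection equals $D_\delta$. Consider the task used there and the generic sets $A_i$.

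Suppose that $M=\{i\colon B\cap A_i\text{ is infinite}\}$ is infinite. It suffices to show that $B\cap V_\xi$ is infinite for all sufficiently large $\xi$. Choose $\sigma$ such that $M$ and all $B\cap A_i$, $i\in M$, are $\sigma$-large. By Lemma~\ref{lem:rates}(a), for every sufficiently large $\xi\ge\sigma$, $\uU$-many $v$ satisfy
\begin{equation}\label{eq:first}
B\cap A_i\cap I_\sigma(v)\ne\emptyset\qquad\text{for all }i\in M\text{ with }i\le s_\xi(v).
\end{equation}

Fix such a $\xi$ and put $J=\{v\colon M\cap I_\sigma(v)\ne\emptyset\}\in\uU$. The set of $v\in J$ for which $J$ misses $[s_{\xi+1}(v),s_\xi(v))$ meets at most one $\xi$-interval within each $(\xi+1)$-interval. It contains no member of a pattern of level $\xi$, so it is not in $\uU$. Far out, $[s_{\xi+1}(v),s_\xi(v))$ is a union of $\sigma$-intervals. Therefore $\uU$-many $v$ satisfy \eqref{eq:first} and admit $i\in M$ with
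\[
s_{\xi+1}(v)\le i<s_\xi(v).
\]
For such $v$ and $i$, choose $u\in B\cap A_i\cap I_\sigma(v)$. If $v$ is large enough, then $I_\xi(u)=I_\xi(v)$, and $(i,u)\in R_\xi$ by \eqref{eq:array}. Hence $u\in V_\xi$. These points $u$ are unbounded, so $B\cap V_\xi$ is infinite.
\end{proof}

\section{Limits along an entangled tower}

A sequence $\langle y_\lambda\colon\lambda<\w_1\rangle$ is \emph{free} if, for each $\mu<\w_1$, the sets $\{y_\lambda\colon\lambda<\mu\}$ and $\{y_\lambda\colon\lambda\ge\mu\}$ have disjoint closures. It \emph{converges} to $z$ if every neighbourhood of $z$ contains a tail of it. Such sequences were studied by Juh\'asz and Szentmikl\'ossy \cite{JS92}. A space of countable tightness has no convergent free $\w_1$-sequence, since the limit would lie in the closure of a countable initial segment and of every tail.

Call a point a \emph{double limit} of $\langle x_n\rangle$ if it is the limit of a sequence of limits of subsequences of $\langle x_n\rangle$.

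\begin{theorem}\label{thm:limits}
Let $\uU$ be generated by an entangled tower. Suppose that $X$ is either
\begin{enumerate}[(1)]
\item regular and sequentially compact, with no convergent free $\w_1$-sequence; or
\item Hausdorff, first countable and countably compact.
\end{enumerate}
Then every sequence in $X$ has a $\uU$-limit, and this point is a double limit of the sequence.
\end{theorem}
\begin{proof}
In both cases $X$ is sequentially compact. Suppose that no double limit of $\langle x_n\rangle$ is a $\uU$-limit. Let $F_\gamma$ be the set of cluster points of $\langle x_n\colon n\in J_\gamma\rangle$, and let $D_\gamma\sub F_\gamma$ be the set of limits of its subsequences. These sets are nonempty and decreasing, and the $F_\gamma$ are closed. By our assumption, every double limit has a neighbourhood missing some $F_\gamma$.

\smallskip
\emph{Claim. Let $S\sub\w_2$ be unbounded, and let $C_\gamma\sub D_\gamma$ be countable for $\gamma\in S$. There are an increasing sequence $\langle\gamma_\lambda\colon\lambda<\w_1\rangle$ in $S$ and a double limit $z$ such that, for each open $O\ni z$, we have $C_{\gamma_\lambda}\sub\overline O$ for all sufficiently large $\lambda$.}

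For each $y\in C_\gamma$ choose an infinite $V\sub J_\gamma$ along which $x_n$ converges to $y$, and let $\vV_\gamma$ be the family of these sets. Take $\gamma_\lambda$ and $A_i$ from Definition~\ref{def:entangled}. Let $z_i$ be a limit of a subsequence of $\langle x_n\colon n\in A_i\rangle$, and let $z$ be a limit of a subsequence of $\langle z_i\rangle$. If $O\ni z$ is open, then $B=\{n\colon x_n\in O\}$ has infinite intersection with infinitely many $A_i$. So, for large $\lambda$, it has infinite intersection with every member of $\vV_{\gamma_\lambda}$. This gives $C_{\gamma_\lambda}\sub\overline O$ and proves the claim.

\smallskip
Assume (2), and choose $y_\gamma\in D_\gamma$. Each $y_\gamma$ is a double limit, so it belongs to only boundedly many $F_\beta$. Hence the $y_\gamma$ are distinct on some unbounded set $S$. Apply the claim with $C_\gamma=\{y_\gamma\}$. The closures of the members of a countable base at $z$ have intersection $\{z\}$. Thus $y_{\gamma_\lambda}=z$ for all large $\lambda$, a contradiction.

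Assume (1). Call $C\sub X$ \emph{bounded} if $\overline C$ misses some $F_\gamma$. There is $\gamma_*$ such that every countable subset of $D_{\gamma_*}$ is bounded. Otherwise we could apply the claim to unbounded countable sets $C_\gamma\sub D_\gamma$. By regularity the resulting $z$ has a bounded open neighbourhood, whose closure would contain an unbounded set.

Choose $y_\gamma\in D_\gamma$ for $\gamma\ge\gamma_*$. A set of size at most $\w_1$ has a cofinal family of at most $\w_1$ countable subsets. So we can recursively choose an unbounded $S\sub\w_2\sm\gamma_*$ such that, for $\gamma\in S$, the closure of each countable subset of $\{y_\beta\colon\beta\in S\cap\gamma\}$ misses $F_\gamma$. Apply the claim with $C_\gamma=\{y_\gamma\}$. By regularity, $\langle y_{\gamma_\lambda}\rangle$ converges to $z$. It is free: its tail from $\mu$ lies in $F_{\gamma_\mu}$, while the closure of its initial segment below $\mu$ misses that set. This contradicts (1).
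\end{proof}

Countably compact sequential Hausdorff spaces are sequentially compact and have countable tightness. Thus Theorems~\ref{thm:model} and~\ref{thm:limits} prove Theorem~\ref{thm:main}.

\section{Consequences}\label{sec:consequences}

\subsection{Independence}

Van Douwen \cite{vD84} proved that $\frakb=\frakc$ gives a family of first countable, locally compact, countably compact Hausdorff spaces whose product is not countably compact. Together with Theorem~\ref{thm:main}, this yields the following.

\begin{corollary}
For each of the following classes of Hausdorff spaces, the assertion that every product of countably compact members of the class is countably compact is independent of ZFC: first countable spaces, regular Fr\'echet spaces, and regular sequential spaces.
\end{corollary}

In particular, the first countable counterexamples obtained by simple extensions cannot be produced in ZFC. It also follows that $\frakb=\w_1$ in our model.

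Regularity is needed for sequential spaces. Take the ZFC family of sequentially compact Hausdorff spaces from \cite{NV92}, and in each factor declare all sequentially open sets to be open. The convergent sequences do not change, so the new factors are sequential and sequentially compact. Their product has a finer topology than before, so it is still not countably compact.

\subsection{Sequentially compact products}

For first countable factors we can also determine when the product is sequentially compact.

\begin{corollary}
In the model of Theorem~\ref{thm:model}, a product of $\kappa$ first countable countably compact Hausdorff spaces, each with at least two points, is sequentially compact if and only if $\kappa<\frakc$.
\end{corollary}
\begin{proof}
Let $\kappa\le\w_1$ and take a sequence in the product. Its $\uU$-limit has a local base of size at most $\w_1$. A single $J_\gamma$ is therefore almost contained in the set of indices determined by each basic neighbourhood, and the sequence converges along $J_\gamma$. If $\kappa\ge\frakc$, the product contains a closed copy of $2^{\frakc}$, which is not sequentially compact.
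\end{proof}

\subsection{The algebra generated by the tower}

The hypothesis on free sequences in Theorem~\ref{thm:limits} cannot be omitted. The Boolean algebra generated by the finite sets and the $J_\gamma$ is superatomic, hence minimally generated, and its Stone space $K$ is sequentially compact. Let $x\in K$ be the trace of $\uU$. No sequence from $\w$ converges to $x$, since $\uU$ has no pseudointersection. No sequence of other non-isolated points converges to $x$, since countably many such points are all excluded by a single $J_\gamma$. Thus $K\sm\{x\}$ is locally compact and sequentially compact, but not $\uU$-compact. This is the construction of Franklin and Rajagopalan \cite{FR71} applied to our tower.

\section{Open questions}

The last example shows that our ultrafilter does not serve for all regular spaces.

\begin{question}
Is it consistent that every product of regular sequentially compact spaces is countably compact?
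\end{question}

A first countable countably compact space which is not $\uU$-compact has a separable closed subspace which is not compact. Nyikos \cite{Nyi90} asked whether separable, first countable, countably compact, non-compact spaces exist in ZFC. They exist in our model, since $\frakb=\w_1$ provides a tower of length $\w_1$ with no pseudointersection, to which \cite{FR71} applies.

\begin{question}
Is there an analogue of an entangled tower, with $\w_1$ replaced by $\w_2$, in a model of $\mathfrak t=\frakb=\w_2<\frakc$? Can it be used to make all separable first countable countably compact spaces compact?
\end{question}

By Theorem~\ref{thm:limits}, every $\uU$-limit in a compact sequential space is reached in two steps of sequential closure. This suggests a way to approach the problem of Arhangel'ski\u{\i} and Franklin \cite{AF68} on sequential order.

\begin{question}
In the model of Theorem~\ref{thm:model}, does every compact sequential space have sequential order at most $2$?
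\end{question}

\end{document}
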